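# A determinant equation, Chen's double sieve and Goldbach's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large even integer has at most $3.145$ times as many representations as a sum of two primes as Hardy and Littlewood predict. The best earlier factor was $3.3907$, due to Lichtman. We also improve the lower bound in Chen's theorem, and give the corresponding results for twin primes.

**Contents.** §1. Introduction. §2. Preliminary lemmas. §3. A determinant equation. §4. A mean value theorem. §5. Chen's double sieve. §6. Functional inequalities for $H$. §7. Proof of Theorem 1. §8. Proofs of Theorems 2 and 3.

## § 1. Introduction

For even $N$, let $D(N)$ count the primes $p<N$ such that $N-p$ is prime. Put
$$\Theta(N)=\frac{C_NN}{(\log N)^2},\qquad C_N=\prod_{p\mid N,\,p>2}\frac{p-1}{p-2}\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big).$$
Hardy and Littlewood [9] conjectured that $D(N)\sim2\Theta(N)$. Bombieri and Davenport [1] proved the upper bound with $8+o(1)$ in place of $2$. Chen's double sieve [4] lowered this to $7.8342$, and Wu [16] obtained $7.8209$. These proofs use the level of distribution $1/2$.

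Lichtman [12] reached $6.7814$, which is the current record (see [10]). His level is at most $153/256$, because the large residue $N$ brings in the known bound towards the Ramanujan conjecture. For a fixed residue, Pascadi [14] reached the level $5/8$ with triply well-factorable weights. His bound for twin primes would correspond here to the constant $6.406$.

**Theorem 1.** *For all sufficiently large even $N$,*
$$D(N)\le 6.29\,\Theta(N).$$

The improvement has three sources.

The first is a variance estimate for a determinant equation, uniform in the determinant (Proposition 1). It replaces the estimates of Deshouillers and Iwaniec [5], and needs only Weil's bound and Young's large sieve for rationals [18]. Determinant equations were studied through Poincaré series on $\mathrm{SL}_2(\mathbb R)$ by Grimmelt and Merikoski [8]. Trading a bound for individual eigenvalues for a density estimate and a fourth moment is also the idea of Steiner [15].

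The second is a more flexible form of the dispersion arguments of Bombieri, Friedlander and Iwaniec [2] and of Maynard [13]. It handles the moduli $p_1\cdots p_k$ with $p_1\cdots p_{i-1}p_i^{5/2}<N^{5/8-\varepsilon}$ for all $i$, and allows the first two primes to be larger.

The third is a version of the double sieve of Chen and Wu adapted to these moduli. The terms that are out of reach are bounded by the switching principle, as in Fouvry and Grupp [6].

Next let $D_{1,2}(N)$ count the primes $p<N$ such that $N-p$ has at most two prime factors. Chen [3] proved $D_{1,2}(N)\ge0.67\,\Theta(N)$. Wu [16, 17] obtained the constants $0.836$ and $0.899$, and a preprint of Li [11] gives $1.9728$.

**Theorem 2.** *For all sufficiently large even $N$, we have $D_{1,2}(N)\ge2.65\,\Theta(N)$.*

Let $\pi_2(x)$ and $\pi_{1,2}(x)$ be the analogous counts for $p+2$ with $p\le x$, and put $\Pi(x)=2C_2x/(\log x)^2$. The next statement may be compared with the constants $3.203$ of [14] and $1.2759$ of [11].

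**Theorem 3.** *For large $x$, we have $\pi_2(x)\le3.145\,\Pi(x)$ and $\pi_{1,2}(x)\ge1.325\,\Pi(x)$.*

**Remark 1.** (i) The natural goal for a sieve is the constant $4+o(1)$ in Theorem 1, which follows from the Elliott–Halberstam conjecture. We do not reach it. Our method stops at the level $5/8$.

(ii) The numerical inequalities below concern integrals of explicit functions. They were evaluated by Simpson's rule or by series expansions, and are rounded in the safe direction.

We write $m\sim M$ for $M\le m<2M$, and put $\varrho(\ell)=\prod_{p\mid\ell}(p+1)$. The number $\varepsilon>0$ is arbitrarily small and may change from line to line.

## § 2. Preliminary lemmas

**Lemma 2.1** (fundamental lemma; [7], Lemma 6.8). *Let $g$ be a sieve density of dimension $\kappa$, and let $s\ge\beta=9\kappa+1$. For $d=p_1\cdots p_r$ with $z>p_1>\dots>p_r$, put $\lambda^+(d)=\mu(d)$ if $p_1\cdots p_mp_m^\beta<z^s$ for all odd $m$. Put $\lambda^+(d)=0$ otherwise, and define $\lambda^-$ in the same way with even $m$. Then $\lambda^\pm$ are upper and lower sieve weights of level $z^s$, and*
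$$\sum_d\lambda^\pm(d)g(d)=(1+O(e^{-s}))\prod_{p<z}(1-g(p)).$$

Write
$$E(f;q,a)=\sum_{n\equiv a\,(q)}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).$$

**Lemma 2.2** ([2], Theorem 0). *Let $x^{1/4}\le Y\le x^{1/2}$. Let $\alpha,\beta$ be bounded sequences supported on $m\le2x/Y$ and $n\sim Y$, and let $\beta$ satisfy the Siegel–Walfisz condition. Then for every $A$,*
$$\sum_{q\le x^{1/2-\varepsilon}}\max_{(a,q)=1}|E(\alpha*\beta;q,a)|\ll x(\log x)^{-A}.$$

**Lemma 2.3** (see [16], Lemma 2.10). *Uniformly for $u$ in compact subsets of $(1,\infty)$, the number of $n\le y^u$ without prime factors below $y$ is $(\omega(u)+o(1))y^u/\log y$. Buchstab's function satisfies $\omega(u)<0.5672$ for $u\ge2$.*

We set $\omega(u)=0$ for $u<1$.

**Lemma 2.4** ([18], Theorem 1.3). *If $\alpha_{\mathbf b}$ is supported on coprime pairs $\mathbf b=(b_1,b_2)$ with $0<|b_1b_2|\le Y$, then*
$$\sum_{q\le P}\ \sideset{}{^*}\sum_{\chi\,(q)}\Big|\sum_{\mathbf b}\alpha_{\mathbf b}\chi(b_1)\bar\chi(b_2)\Big|^2\ll(P^2+Y)^{1+\varepsilon}\sum|\alpha_{\mathbf b}|^2.$$

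For squarefree $\ell$ and $\boldsymbol\omega\in\mathbb P^1(\mathbb Z/\ell)$, put
$$\psi_{\ell,\boldsymbol\omega}(\mathbf b)=\prod_{p\mid\ell}\Big(\mathbf 1[p\mid\boldsymbol\omega\cdot\mathbf b]-\frac1{p+1}\Big).$$

**Lemma 2.5.** *Let $Y\ge1$. If $\alpha_{\mathbf b}$ is supported on vectors with $\gcd(b_1,b_2)=n$ and $|b_1b_2|\le Y$, then*
$$\sum_{\ell\sim P}\frac{\mu^2(\ell)}{\varrho(\ell)}\sum_{\boldsymbol\omega}\Big|\sum_{\mathbf b}\alpha_{\mathbf b}\psi_{\ell,\boldsymbol\omega}(\mathbf b)\Big|^2\ll(nPY)^\varepsilon\Big(1+\frac Y{P^2}\Big)\sum|\alpha_{\mathbf b}|^2.$$

*Proof.* First let $n=1$. The four vectors with $b_1b_2=0$ are harmless, since $\sum_{\boldsymbol\omega}\psi_{\ell,\boldsymbol\omega}(\mathbf b)^2\le1$.

Push $\alpha$ forward to $\mathbb P^1(\mathbb Z/\ell)$. The sum over $\boldsymbol\omega$ is the squared norm of its projection onto $\bigotimes_{p\mid\ell}\mathcal S_p$, where $\mathcal S_p$ is the space of functions on $\mathbb P^1(\mathbb F_p)$ with sum zero. An orthonormal basis of $\mathcal S_p$ consists of the functions $(p-1)^{-1/2}\chi(b_1)\bar\chi(b_2)$ with $\chi\ne\chi_0$, and two combinations of $\mathbf 1[p\mid b_1]$, $\mathbf 1[p\mid b_2]$ and $1/p$ with bounded coefficients. So the left side is
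$$\ll P^{\varepsilon-1}\sum_{\ell_0\ell_1\ell_2\ell_3\sim P}\frac1{\ell_0\ell_3^2}\ \sideset{}{^*}\sum_{\chi\,(\ell_0)}\Big|\sum_{\ell_1\mid b_1,\ \ell_2\mid b_2}\alpha_{\mathbf b}\chi(b_1)\bar\chi(b_2)\Big|^2.$$
Fix $\ell_1,\ell_2,\ell_3$ and apply Lemma 2.4 to $(b_1/\ell_1,b_2/\ell_2)$. This gives
$$(PY)^\varepsilon\ell_3^{-1}(1+Y/P^2)\sum_{\ell_1\mid b_1,\,\ell_2\mid b_2}|\alpha_{\mathbf b}|^2,$$
and the divisor bound finishes this case.

For general $n$, fix $f=(n,\ell)$. Then $\psi_{\ell,\boldsymbol\omega}(\mathbf b)=f\varrho(f)^{-1}\psi_{\ell/f,\boldsymbol\omega}(\mathbf b/n)$, and we apply the first case with $P/f$ and $\max(1,Y/n^2)$. ∎

Let $G=\mathrm{SL}_2(\mathbb R)$, $\Gamma=\mathrm{SL}_2(\mathbb Z)$ and $u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix}$. For squarefree $r=r_1r_2$, let $\Gamma'\subset\Gamma$ consist of the matrices whose upper right entry is divisible by $r_1$ and whose lower left entry is divisible by $r_2$. For a continuous function $T$ on $G/\Gamma'$, let $\|T\|$ be its $L^2$ norm for the invariant probability measure, and put
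$$I_T(h)=\frac1{r_2}\int_0^{r_2}T(hu_t)\,e(-\Delta t/r_2)\,dt,\qquad h_0=\mathrm{diag}\big(\sqrt{r_2/X},\sqrt{X/r_2}\big).$$

**Lemma 2.6.** *Let $\Delta$ be an integer with $0<|\Delta|\ll X$ and $(\Delta,r)=1$, and let $r\ll X^{1/2}$. For every fixed compact $\Omega\subset G$,*
$$\int_\Omega|I_T(hh_0)|\,dh\ll X^{-1/4+\varepsilon}\|T\|.$$

*Proof.* We have $I_T(hu_t)=e(\Delta t/r_2)I_T(h)$, so $|I_T(h)|$ depends only on the second column of $h$. Put $\Upsilon=I_T/|I_T|$ where this column has length $O(\sqrt{X/r_2})$ and $I_T\ne0$, and $\Upsilon=0$ elsewhere. Let $U=\{u_t:t\in r_2\mathbb Z\}$ and $P(h)=\sum_{\gamma\in\Gamma'/U}\Upsilon(h\gamma)$. With a fixed Haar measure, the integral in the lemma is
$$\ll X^{-1}\int_{G/U}T\bar\Upsilon=X^{-1}\int_{G/\Gamma'}T\bar P.$$

Now unfold $\int|P|^2$. The elements $\pm1$ contribute $O(X)$. The double cosets with upper right entry $\beta\ne0$ are represented by
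$$u_{\alpha'/\beta}\,w_\beta\,u_{\alpha/\beta},\qquad w_\beta=\begin{pmatrix}0&\beta\\-1/\beta&0\end{pmatrix},\qquad\alpha\alpha'\equiv1\pmod{r_2\beta}.$$
They contribute the Kloosterman sum $S(\Delta,\Delta;r_2|\beta|)$ times $\int_G\Upsilon(hw_\beta)\bar\Upsilon(h)\,dh$. In this integral the two columns of $h$ have lengths $O(\sqrt{X/r_2}/|\beta|)$ and $O(\sqrt{X/r_2})$. Hence it is $O(X/(r_2|\beta|))$, and it vanishes unless $r_2|\beta|\ll X$. By Weil's bound,
$$\int_{G/\Gamma'}|P|^2\ll X+X\sum_{r\mid c,\ c\ll X}\tau(c)(c,\Delta)^{1/2}c^{-1/2}\ll X^{3/2+\varepsilon}/r.$$
Since $G/\Gamma'$ has volume $\asymp\varrho(r)$, Cauchy's inequality gives the result. ∎

## § 3. A determinant equation

Assign to each prime a type, $1$ or $2$. For squarefree $\ell$, let $\ell^{(i)}$ be the product of its primes of type $i$. For $\mathbf v\in\mathbb Z^2$ put
$$\mathbf 1_\ell(\mathbf v)=\mathbf 1[\ell^{(1)}\mid v_1,\ \ell^{(2)}\mid v_2],\qquad\psi_\ell=\prod_{p\mid\ell}\Big(\mathbf 1_p-\frac1{p+1}\Big).$$
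Let $C,D,K,L_1,L_2\ge1$ and $\Delta\in\mathbb Z$ satisfy
$$X=KCD,\qquad L=L_1L_2\ll X^{1/4},\qquad0<|\Delta|\ll X.$$
Let $\mathcal L$ be the set of squarefree $\ell$ coprime to $\Delta$ with $\ell^{(i)}\le L_i$. For $w\in C_c^\infty(\mathbb R)$ put
$$[f]_{c,d}=\sum_{v_1c-v_2d=\Delta}f(\mathbf v)\,w\Big(\frac{v_1}{Kd}\Big),$$
$$\mathcal E=\frac1K+\frac1C+\frac1D+\frac{L_1^2C+L_2^2D}X+\frac{K^{-1/2}L+L^{3/4}}{X^{1/4}}.$$
Implied constants depend on the support of $w$, and polynomially on finitely many of its derivatives.

**Proposition 1.** *Let $\Xi=\sum\gamma_\ell\psi_\ell$, where $|\gamma_\ell|\le1$ and the sum is over $\ell\in\mathcal L$ with $\ell>KX^{-\varepsilon}$. Then*
$$\sum_{\substack{c\asymp C,\ d\asymp D\\(c,d)=1}}|[\Xi]_{c,d}|^2\ll KX^{1+O(\varepsilon)}\mathcal E.$$

*Proof.* We may assume $K\le LX^\varepsilon$.

**1° Reduction to coprime moduli.** For given $c,d$, the solutions $\mathbf v$ fall into classes modulo $\mathbb Z\binom dc$. There is exactly one class if $(c,d)=1$. Add the squared sums over the classes of the other pairs, insert smooth weights, and expand. We obtain the majorant
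$$\sum_{|j|\ll K}\ \sum_{\det g=\Delta}\Xi(\mathbf v)\bar\Xi(\mathbf v')W_j(g),\qquad g=\begin{pmatrix}v_1&d\\v_2&c\end{pmatrix},\quad\mathbf v'=g\binom1j.$$
Here $W_j$ is a smooth function of $v_1/KD$, $d/D$, $v_2/KC$, $c/C$, with uniformly bounded support and derivatives. On its support $c\asymp C$ and $d\asymp D$.

Consider $j=0$. There are $O(X^{1+\varepsilon})$ matrices $g$, and $\Xi(\mathbf v)\ll X^\varepsilon$ if $v_1v_2\ne0$. The terms with $v_1v_2=0$ contribute $O(X^\varepsilon(L_1^2C+L_2^2D))$. Both contributions are acceptable.

Now let $j\ne0$. For a function $f(g)$ with squarefree period coprime to $\Delta$, let $\mathbb Ef$ be its mean over the residue classes of determinant $\Delta$. With $\delta$ the Dirac mass, define
$$R_j(f)=\sum_{\det g=\Delta}f(g)W_j(g)-\mathfrak M_j\,\mathbb Ef,\qquad\mathfrak M_j=\frac6{\pi^2}\sum_{n\mid\Delta}\frac1n\int W_j(g)\,\delta(\det g-\Delta)\,dg.$$
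Then $\mathfrak M_j\ll X^{1+\varepsilon}$. The mean of $\psi_\ell(\mathbf v)\psi_{\ell'}(\mathbf v')$ is zero unless $\ell=\ell'$, and then has absolute value at most $(\ell,j)/\ell^2$. Since $\ell>KX^{-\varepsilon}$, the main terms contribute $X^{1+O(\varepsilon)}$ in total.

If $p\nmid\det g$, then $\mathbf 1_p(\mathbf v)\mathbf 1_p(\mathbf v')=\mathbf 1[p\mid j]\mathbf 1_p(\mathbf v)$. Hence
$$\psi_p(\mathbf v)\psi_p(\mathbf v')=\mathbf 1[p\mid j]\Big(\psi_p(\mathbf v)+\frac1{p+1}\Big)-\frac{\psi_p(\mathbf v)+\psi_p(\mathbf v')}{p+1}-\frac1{(p+1)^2}.$$
Applying this to the common primes of $\ell$ and $\ell'$ gives
$$\Xi(\mathbf v)\bar\Xi(\mathbf v')=\sum_{k\mid j}\ \sum_{\substack{\ell_1,\ell_2\in\mathcal L\\(\ell_1,\ell_2)=1}}\beta_k(\ell_1,\ell_2)\psi_{\ell_1}(\mathbf v)\psi_{\ell_2}(\mathbf v'),\qquad\beta_k\ll X^\varepsilon\frac{(k,\ell_1)}k.$$

Put $r=\ell_1\ell_2$ and $r_i=r^{(i)}$. Exchanging the rows of $g$ exchanges the two types. So it suffices to treat the terms with $r_2D^2\le r_1C^2$, that is,
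$$M:=r_2D/C\le r^{1/2}.\tag{3.1}$$
In these terms expand $\psi_p=\mathbf 1_p-1/(p+1)$ for every $p\mid r_2$. This preserves both (3.1) and the bound for $\beta_k$. Writing $\phi_\ell=\psi_{\ell^{(1)}}\mathbf 1_{\ell^{(2)}}$, we are left with
$$\sum_k\sum_{\ell_1,\ell_2}\frac{(k,\ell_1)}k\Big|\sum_{j\ne0,\ k\mid j}R_j\big(\phi_{\ell_1}(\mathbf v)\phi_{\ell_2}(\mathbf v')\big)\Big|,\tag{3.2}$$
where $\ell_1,\ell_2\in\mathcal L$ are coprime and satisfy (3.1).

**2° Poisson summation.** Let $\mathbf x,\mathbf y$ be the rows of $g$, so that $\det g=\mathbf x\wedge\mathbf y$. Put $\xi_p(\mathbf x)=\mathbf 1[p\mid x_1]$ for $p\mid\ell_1$, and $\xi_p(\mathbf x)=\mathbf 1[p\mid x_1+jx_2]$ for $p\mid\ell_2$.

For $p\mid r_2$, replace the factor $\xi_p(\mathbf y)$ by $\xi_p(\mathbf y)-\frac p{p+1}\mathbf 1[p\mid\mathbf y]$. This changes nothing when $\det g=\Delta$. The Fourier transform of the new factor modulo $p$, for the pairing $\wedge$, is $p\big(\xi_p-\frac1{p+1}\big)$.

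Detect $\det g=\Delta$ by $\int_0^1e(\tau(\mathbf x\wedge\mathbf y-\Delta))\,d\tau$, and apply Poisson summation in $\mathbf y$. The sum over $g$ in $R_j$ becomes
$$\frac1{r_2}\int_0^1e(-\Delta\tau)\sum_{\mathsf m}\psi_{\ell_1}(\mathbf b)\psi_{\ell_2}(\mathbf b')\,\widehat W_j\Big(\mathbf x,\frac{\mathbf y}{r_2}+\tau\mathbf x\Big)d\tau.\tag{3.3}$$
Here $\mathsf m$ runs over all integer matrices, with rows $\mathbf x,\mathbf y$, and
$$\mathbf b=\mathsf m\binom10,\qquad\mathbf b'=\mathsf m\binom1j,\qquad\widehat W_j(\mathbf x,\mathbf z)=\int W_j(\mathbf x,\mathbf y)e(\mathbf z\wedge\mathbf y)\,d\mathbf y.$$

**3° Singular matrices.** Write $\mathbf x=n\mathbf x_0$ with $\mathbf x_0$ primitive, and $\mathbf y=i\mathbf x_0$. Split $i$ into classes modulo $nr_2$ and unfold the integral. The contribution to (3.3) is
$$\sum_{\mathbf x}n\mathbf 1[n\mid\Delta]\,J(\mathbf x)\prod_{p\mid r_1}\Big(\xi_p(\mathbf x)-\frac1{p+1}\Big)\prod_{p\mid r_2}\frac{1-\xi_p(\mathbf x)}p,\tag{3.4}$$
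where $J(\mathbf x)=\int W_j(\mathbf x,\mathbf y)\,\delta(\mathbf x\wedge\mathbf y-\Delta)\,d\mathbf y$. The function $J$ is $O(C/D)$, and is smooth on the scales $KD$ in $x_1$ and $D$ in $x_2$.

We claim that for $s\mid r$,
$$\sum_{\mathbf x}n\mathbf 1[n\mid\Delta]\,J(\mathbf x)\prod_{p\mid s}\xi_p(\mathbf x)=\frac{\mathfrak M_j}{\varrho(s)}+O\Big(X^\varepsilon C\Big(1+\frac Ks\Big)\Big).$$
Only $(x_2,s)=1$ occurs, and then $x_1$ lies in one class modulo $s$. Write $n\mathbf 1[n\mid\Delta]=\sum_{m\mid n}\vartheta(m)$, where $|\vartheta(m)|\le\tau(m)(m,\Delta)$. Replacing the sum over $x_1$ by an integral costs $O(X^\varepsilon C)$. Doing the same for $x_2$ costs $O(X^\varepsilon KC/s)$. What remains is
$$\frac{\varphi(s)}{s^2}\sum_{(m,s)=1}\frac{\vartheta(m)}{m^2}\int J=\frac{\mathfrak M_j}{\varrho(s)},$$
which proves the claim.

Therefore (3.4) equals
$$\mathbf 1[r_1=1]\frac{\mathfrak M_j}{\varrho(r_2)}+O\Big(X^\varepsilon\frac C{r_2}\Big(1+\frac K{r_1}\Big)\Big).$$
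The first term is exactly the one subtracted in $R_j$. The errors contribute $O(X^\varepsilon KC(L_1^2+K))$ to (3.2), which is acceptable.

**4° Nonsingular matrices.** Let $\mathsf d=\mathrm{diag}((KM)^{-1/2},(K/M)^{1/2})$ and $t=r_2\tau$. Rescaling shows that
$$\widehat W_j(\mathbf x,\mathbf y/r_2+\tau\mathbf x)=KC^2\,V_j(h_0u_t\mathsf m\mathsf d),$$
where the $V_j$ are uniformly Schwartz and independent of $\ell_1,\ell_2$. With negligible error we truncate them smoothly at norm $X^\varepsilon$. The nonsingular matrices then contribute $XM^{-1}I_T(h_0)$ to the inner sum of (3.2), where
$$T(h)=\sum_{j\ne0,\ k\mid j}\ \sum_{\det\mathsf m\ne0}\psi_{\ell_1}(\mathbf b)\psi_{\ell_2}(\mathbf b')V_j(h\mathsf m\mathsf d)$$
is a function on $G/\Gamma'$.

Fix $k$ and dyadic ranges $\ell_i\sim P_i$, $M\sim M_0$. By (3.1), $M_0\ll(P_1P_2)^{1/2}$. Apply Sobolev's inequality in the four variables $(h,M)$, and then Lemma 2.6. This bounds $I_T(h_0)$ by $X^{-1/4+\varepsilon}$ times an average of norms $\|T\|$. In these, $V_j$ is replaced by one of finitely many derivatives, and $M\asymp M_0$ is a parameter independent of $\ell_1,\ell_2$.

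Represent each point of $G/\Gamma$ by a matrix $h$ whose columns form a reduced basis. Then $|b_1b_2|\ll|h\mathbf b|^2\ll X^\varepsilon KM$ on the support, and likewise for $\mathbf b'$. For $\gamma\in\Gamma$,
$$T(h\gamma^{-1})=\sum_{\mathbf b,\mathbf b'}\mathcal K_h(\mathbf b,\mathbf b')\,\psi_{\ell_1,\boldsymbol\omega_1}(\mathbf b)\,\psi_{\ell_2,\boldsymbol\omega_2}(\mathbf b').$$
Modulo a prime of type $i$, the point $\boldsymbol\omega_1$ or $\boldsymbol\omega_2$ is the $i$th row of $\gamma$. Thus $(\boldsymbol\omega_1,\boldsymbol\omega_2)$ is uniformly distributed as $\gamma$ runs over $\Gamma'\backslash\Gamma$. The kernel $\mathcal K_h$ is independent of $\ell_1,\ell_2$. It is a sum of $O(X^\varepsilon)$ values $V_j(h\mathsf m\mathsf d)$, because $j$ divides $\det(\mathbf b,\mathbf b')\ne0$.

Separate the greatest common divisors $n,n'$ of the coordinates of $\mathbf b,\mathbf b'$. Minkowski's inequality and two applications of Lemma 2.5 give
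$$\Big(\sum_{\ell_1,\ell_2}\|T\|^2\Big)^{1/2}\ll X^\varepsilon\prod_{i=1}^2\Big(1+\frac{KM}{P_i^2}\Big)^{1/2}\sum_{n,n'\le X^{O(1)}}\Big(\sum_j\mathcal N_j(n,n')\Big)^{1/2}.\tag{3.5}$$
Here $\mathcal N_j(n,n')$ is the mean, over $h\in G/\Gamma$, of the number of nonsingular $\mathsf m$ with $n\mid\mathbf b$, $n'\mid\mathbf b'$ and $\|h\mathsf m\mathsf d\|\ll X^\varepsilon$.

The divisibility conditions place both rows of $\mathsf m$ in a lattice of index $\iota=nn'/(n,n',j)$. Such matrices with determinant $\pm\iota m$ form $O(m^{1+\varepsilon})$ orbits under $\Gamma$. By unfolding, each orbit contributes $O(X^\varepsilon M/(\iota m))$, and contributes nothing unless $\iota m\ll X^\varepsilon M$. Hence $\mathcal N_j\ll X^\varepsilon M^2/\iota^2$.

With $n_0=(n,n')$ we have $\sum_j(n_0,j)^2\ll X^\varepsilon(n_0,k)^2n_0K/k$. So the sum over $n,n'$ in (3.5) is $O(X^\varepsilon M(K/k)^{1/2})$. Also $\sum_{\ell_1,\ell_2}(k,\ell_1)^2/k^2\ll X^\varepsilon P_1P_2/k$. By Cauchy's inequality, our range contributes to (3.2)
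$$\ll\frac{X^{3/4+\varepsilon}K^{1/2}}k\prod_{i=1}^2\Big(P_i+\frac{KM_0}{P_i}\Big)^{1/2}\ll\frac{X^{3/4+\varepsilon}K^{1/2}}k\big(L^2+KL^{3/2}+K^2\big)^{1/2}.$$
Sum over $k$ and the dyadic ranges, and recall that $K\le LX^\varepsilon$. ∎

**Proposition 2.** *Let $\gamma_\ell\ll1$ be supported on $\ell\in\mathcal L$ without prime factors below $y$. Let $\mathcal S$ be a set of $O(CD/F)$ coprime pairs $c\asymp C$, $d\asymp D$. Then*
$$\sum_{(c,d)\in\mathcal S}\Big|\sum_\ell\gamma_\ell\,[\mathbf 1_\ell-1/\ell]_{c,d}\Big|\ll\frac{X^{1+\varepsilon}}F\Big(\frac1y+(F\mathcal E)^{1/2}\Big).$$
*The weight $w$ may depend on $(c,d)$, provided it stays in a bounded subset of $C_c^\infty(\mathbb R)$.*

*Proof.* Fourier inversion reduces the statement to a fixed weight. Since $\mathbf 1_\ell=\sum_{\ell'\mid\ell}\psi_{\ell'}/\varrho(\ell/\ell')$,
$$\sum\gamma_\ell(\mathbf 1_\ell-1/\ell)=\sum_{\ell\ge y}\gamma'_\ell\psi_\ell+O(X^\varepsilon/y),\qquad\gamma'_\ell\ll X^\varepsilon.$$
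Along the line $v_1c-v_2d=\Delta$, the function $\psi_p$ has mean $1/(p(p+1))$ or $-1/(p+1)$, the latter only if $p\mid cd$. For $\ell\le KX^{-\varepsilon}$, Poisson summation therefore gives $[\psi_\ell]_{c,d}\ll K(\ell,cd)/\ell^2$. These $\ell$ contribute $O(KX^\varepsilon/y)$ for each pair. For the other $\ell$, use Cauchy's inequality and Proposition 1. ∎

## § 4. A mean value theorem

Call a tuple $\mathbf t=(t_1,\dots,t_k)$ of positive numbers *admissible* if, for each $i$, one of the following holds:
$$t_1+\dots+t_{i-1}+\tfrac52t_i<\tfrac58;\tag{4.1}$$
$$i=1,\quad t_1<\tfrac13;\tag{4.2}$$
$$i=2,\quad t_2<\tfrac15,\quad2t_1+3t_2<1.\tag{4.3}$$
It is *$\eta$-admissible* if the inequalities hold with $2\eta$ to spare. Put $\sigma=\sigma(\mathbf t)=\frac58-\sum t_i$. In this section $\eta$ is small, $0<\eta'\le\eta/4$, and
$$\tfrac13-\tfrac\eta2\le\nu\le\tfrac12-\eta'.\tag{4.4}$$

**Lemma 4.1.** *If $\mathbf t$ is $\eta$-admissible, there are a set $I$ of indices and numbers $e_i\in\{0,1,2\}$ such that*
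$$\delta_0=\nu-\sum_{i\notin I}t_i,\qquad\delta_1=\frac14-\sum_{i\in I}e_it_i,\qquad\delta_2=1-2\nu-\sum_{i\in I}(2-e_i)t_i$$
*satisfy*
$$\delta_0\ge\eta/2,\qquad\delta_1\ge\eta/4,\qquad\delta_2\ge2\eta',\qquad2\delta_1+\delta_2\ge\min(\delta_0,0.09).\tag{4.5}$$
*If also $\sigma\le\frac18+\frac\eta{50}$, then*
$$\tfrac14\delta_0-\delta_1-\tfrac12\delta_2\le-\tfrac\eta8,\qquad\delta_0-\delta_1-\tfrac1{12}\le-\tfrac\eta8.\tag{4.6}$$

*Proof.* We always have $2\sigma=2\delta_0+\delta_1+\delta_2$. The empty tuple satisfies (4.5), and we add the $t_i$ in order. If $\delta_0\ge t_i+\eta/2$, leave $i$ out of $I$. This is always possible for $i=1$.

Suppose that $\delta_0<t_i+\eta/2$. Under (4.1) we have $\delta_1+\delta_2>3t_i+3\eta$. The nonnegative numbers $\delta_1-\eta/4$ and $\delta_2-2\eta'$ thus have sum at least $3t_i$, so two copies of $t_i$ can be subtracted from them. This determines $e_i$, and afterwards $\delta_1+\delta_2>t_i+3\eta>\delta_0$.

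Under (4.3) we have $\nu<t_1+t_2+\eta/2$. The choice $e_2=1$ gives $\delta_2>\eta$ and $\delta_1>0.05$. This proves (4.5).

The first part of (4.6) follows from (4.5) and $\delta_0\le\sigma<0.13$. For the second, note that $2\sigma\ge2\delta_0-\delta_1+\min(\delta_0,0.09)$. So either $\delta_0\le\frac23\sigma+\frac13\delta_1$ or $\delta_0\le\sigma-0.045+\frac12\delta_1$, and each suffices. ∎

**Proposition 3.** *Fix $\eta,\eta',\zeta>0$. Let $\alpha,\beta$ be as in Lemma 2.2, with $Y=x^\nu$ satisfying (4.4), and let $\beta$ be supported on integers without prime factors below $x^\zeta$. Let $\mathbf t$ be $\eta$-admissible with all $t_i\ge\zeta$. Let $\lambda=\lambda_0*\pi_1*\dots*\pi_k$, where all factors are bounded, $\lambda_0$ is supported on $[1,x^{\eta/100}]$, and $\pi_i$ is supported on primes $p\sim x^{t_i}$. Then for every $A$, uniformly for $0<|a|\le x$,*
$$\sum_{(q,a)=1}\lambda(q)E(\alpha*\beta;q,a)\ll x(\log x)^{-A}.$$

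*Proof.* Restrict $\lambda_0$ to a dyadic range. Write the modulus as $q_1q$, where $q\asymp Q_2$ is the product of the primes with indices in $I$, and $q_1\asymp Q_1$. By Lemma 2.2 we may assume $Q_1Q_2\ge x^{1/2-\eta/100}$. Then (4.6) holds. Put $F=Y/Q_1$, so that
$$x^{\eta/3}\le F\ll x^{\delta_0},\qquad YQ_2\ll x^{5/8}.$$

Let $\gamma_q$ be the coefficient of $q$, and put $g(s)=\sum_q\gamma_q(\mathbf 1[q\mid s]-1/q)$. With $s=(mn-a)/q_1$,
$$\sum_q\gamma_qE(\alpha*\beta;q_1q,a)=\sum_{mn\equiv a\,(q_1)}\alpha_m\beta_ng(s)+E(\alpha*\beta;q_1,a)\sum_q\frac{\gamma_q}q+O\Big(\frac{x^{1-\zeta+\varepsilon}}{q_1}\Big).$$
Lemma 2.2 disposes of the middle term. Let $w_0\ge\mathbf 1_{[0,2]}$ be smooth and compactly supported. By Cauchy's inequality it suffices to show, for some $\delta>0$, that
$$\sum_{\substack{q_1\asymp Q_1\\(q_1,a)=1}}\sum_mw_0\Big(\frac{mY}x\Big)\Big|\sum_{n:\ mn\equiv a\,(q_1)}\beta_ng(s)\Big|^2\ll x^{1-\delta}F.\tag{4.7}$$

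Expand the square, with variables $n,n',s,s',q,q'$. We have $g(s)\ll1$ for $s\ne0$, and $g(0)\ll Q_2$. So the terms $n=n'$ give $O(x^\varepsilon(x+Q_1Q_2^2))=O(x^{1+\varepsilon})$. Otherwise $n'=n+hq_1$ with $0<|h|\ll F$, and
$$n's-ns'=-ah.\tag{4.8}$$
Put $Z(q,q')=\mathbf 1[q\mid s,\ q'\mid s']-1/qq'$. Then
$$g(s)\bar g(s')=\sum_{q,q'}\gamma_q\bar\gamma_{q'}\Big(Z(q,q')-\frac{Z(q,1)}{q'}-\frac{Z(1,q')}q\Big).$$
We first treat $Z(q,q')$.

Call a term *bad* if $(n'q,nq')>1$, or $(qq',h)>1$, or $qq'$ is not squarefree. Consider a bad term with $q\mid s$ and $q'\mid s'$. By (4.8) there is a prime $p\ge x^\zeta$ such that $p\mid(h,nss')$, or $p^2\mid s$, or $p^2\mid s'$. Suppose $ss'\neq0$. Given $m$ and $n$, there are $O(x^\varepsilon)$ choices of $q_1$ and of $p\mid ns$, and $O(F/p)$ choices of $h$ divisible by $p$. Only $O(x^{1-\zeta+\varepsilon})$ pairs $(m,n)$ have $p^2\mid mn-a$ for some such $p$. The same holds with $n',s'$. The terms with $ss'=0$ give $O(x^\varepsilon FQ_1Q_2)$, and the part $1/qq'$ is estimated similarly. Thus any set of bad terms may be removed or inserted at a cost $O(x^{1-\zeta+\varepsilon}F)$.

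Write $q=r\ell^{(1)}$ and $q'=r'\ell^{(2)}$. Here $\ell^{(1)}$ contains the primes of $q$ with $e_i\ge1$, and $\ell^{(2)}$ contains the primes of $q'$ with $e_i=2$. Put
$$c=n'r,\qquad d=nr',\qquad\mathbf v=(s/r,s'/r'),\qquad\Delta=-ah.$$
We keep only the conditions that $(c,d)=1$ and that $\ell=\ell^{(1)}\ell^{(2)}$ is squarefree and coprime to $\Delta$.

Since $(n,n')=1$, the integer solutions of $v_1c-v_2d=\Delta$ correspond bijectively to the integers $m=(a+q_1rv_1)/n$ with $r\mid s$ and $r'\mid s'$. These form one class modulo $q_1rr'$. Let $L_i$ be the size of $\ell^{(i)}$. The parameters of §3 are
$$X=xF,\qquad C\asymp\frac{YQ_2}{L_1},\qquad D\asymp\frac{YQ_2}{L_2},\qquad L\asymp x^{1/4-\delta_1},\qquad K\asymp\frac x{Yq_1rr'}\asymp Fx^{\delta_2}.$$
As $K$ is a positive power of $x$, Poisson summation gives, with negligible error,
$$\sum_mw_0(mY/x)Z(q,q')=[\mathbf 1_\ell-1/\ell]_{c,d}.$$
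The weight depends only on $n,r,r',q_1$, and it stays in a bounded subset of $C_c^\infty$ because $|a|\le x$.

To give the primes types, average over all assignments. A given pair $(\ell^{(1)},\ell^{(2)})$ matches a random assignment with probability $2^{-\sum e_i}$, so this costs a bounded factor.

For fixed $h$ there are $O(YQ_1)=O(Y^2/F)$ pairs $(n,n')$. Hence there are $O(CD/F)$ pairs $(c,d)$, each occurring $O(x^\varepsilon)$ times. By Proposition 2, each $h$ contributes $O\big(x^{1+\varepsilon}(x^{-\zeta}+(F\mathcal E)^{1/2})\big)$. Finally,
$$F\mathcal E\ll x^{-\delta_2}+\frac L{Q_1Q_2}+\frac{LYQ_2}x+x^{\delta_0/4-\delta_1-\delta_2/2}+x^{\frac34(\delta_0-\delta_1-1/12)}.$$
This is a negative power of $x$ by (4.5) and (4.6).

For $Z(q,1)$ take $r'=\ell^{(2)}=1$ and $D=Y$. Then $K$ increases and $L$ decreases, while $F/D=1/Q_1\ll x^{-1/5}$. So the same conclusion holds. The term $Z(1,q')$ is symmetric. This proves (4.7). ∎

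## § 5. Chen's double sieve

A *bilinear set* is a finite union of multisets of the following kind. Take the products $p_1\cdots p_r<N$ whose exponents $\log p_i/\log N$ lie in a fixed polytope bounded away from the coordinate hyperplanes. We require each product to have a divisor in $[N^{1/3},N^{2/3}]$.

In this section $\mathcal B$ is either the set of primes below $N$, or a bilinear set with $|\mathcal B|\gg N/\log N$. Put $\mathcal A=\{N-b:b\in\mathcal B\}$. Let $S(\mathcal A_d,z)$ count the $n\in\mathcal A$ such that $d\mid n$ and $n/d$ has no prime factor below $z$.

A *region* $\mathcal R$ is a compact full-dimensional polytope of admissible $k$-tuples. We allow $k=0$. We write $d\in\mathcal R$ if $d=p_1\cdots p_k$ has its exponents in $\mathcal R$, counting tuples with multiplicity. Following [16], put $\underline d=N^{5/8}/d$ and
$$\Phi(\mathcal R,s)=\sum_{d\in\mathcal R}S(\mathcal A_d,\underline d^{1/s}),\qquad\Theta(\mathcal R)=\frac{4C_N|\mathcal B|}{\log N}\int_{\mathcal R}\frac{d\mathbf t}{\sigma(\mathbf t)\,t_1\cdots t_k}.$$
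Let $\Phi^+(\mathcal R,s)$ and $\Phi^-(\mathcal R,s)$ be the upper and lower limits of $\Phi(\mathcal R,s)/\Theta(\mathcal R)$ as $N\to\infty$.

The upper bound sieve, applied to $m(N-dm)$, shows that a thin layer of exponents contributes in proportion to its volume. We may therefore ignore the boundary of the admissible set.

**Proposition 4.** *For $s\ge30$ we have $\Phi^\pm(\mathcal R,s)=\frac s{2e^\gamma}\big(1+O(e^{-s/3})\big)$, with an absolute implied constant.*

*Proof.* Let $y=N^\zeta$ with $\zeta$ small, and put
$$V(y)=\prod_{p<y,\ p\nmid N}\Big(1-\frac1{p-1}\Big)\sim\frac{2e^{-\gamma}C_N}{\log y}.$$
Subdivide $\mathcal R$ so that $\sigma$ is nearly constant. Sift by the primes in $[y,N^{\sigma/s})$, using the weights of Lemma 2.1 with $\kappa=1$ and level $N^{\sigma/2}$. The resulting extensions of the tuples of $\mathcal R$ are $\eta$-admissible, with $\eta$ independent of $\zeta$. The sum of the reciprocals of the moduli is $O_{\mathcal R}(1/\zeta)$. Since we may let $\zeta\to0$, it suffices to prove
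$$\sum_{d\in\mathcal R'}S(\mathcal A_d,y)=\big(1+O(e^{-1/\sqrt\zeta})\big)|\mathcal B|V(y)\sum_{d\in\mathcal R'}\frac1d+o(\Theta(N))\tag{5.1}$$
for polytopes $\mathcal R'$ of $\eta$-admissible tuples with all $t_i\ge\zeta$. Elements $b\le N/(\log N)^3$ and moduli with $(d,N)>1$ are negligible.

Let $\mathcal B$ be bilinear. Cut all prime variables into intervals of ratio $1+1/\log N$. By positivity we may approximate $\mathcal B$ and $\mathcal R'$ from inside and outside by unions of boxes. Each box of $\mathcal B$ is a convolution $\alpha*\beta$ with $\frac13-o(1)\le\nu\le\frac12+o(1)$.

For $\nu\le\frac12-\eta'$, use Lemma 2.1 with level $N^{\eta/100}$, and Proposition 3. The relative error is $O(e^{-\eta/(100\zeta)})$. The other boxes contribute $O_\zeta(\eta'\Theta(N))$, as one sees by fixing $n$ and sifting $m(N-mn)$. Letting $\eta'\to0$ proves (5.1).

Let $\mathcal B$ be the set of primes. On the integers $b\in(N^{1/2},N)$ without prime factors below $y$, its indicator function is $\sum\mu(m)$, taken over the $m\mid b$ whose prime factors are below $N^{1/2}$. The total absolute mass of this expansion is $O(\zeta^{-2}N/\log N)$.

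The terms with $m>N^{1/3}$ form bilinear sets with signs, and we have just treated these. For $m\le N^{1/3}$ we may assume $(m,d)=1$. Then $b/m$ runs over a progression with $\gg N^{1/24}$ terms. Lemma 2.1, applied in dimension two to $b(N-b)$, gives the expected count with relative error $O(e^{-1/(30\zeta)})$. Adding the pieces proves (5.1). ∎

Let $F,f$ be the functions of the linear sieve, and put $A(s)=sF(s)/2e^\gamma$ and $B(s)=sf(s)/2e^\gamma$. For $s>2$ they satisfy $A'(s)=B(s-1)/(s-1)$ and $B'(s)=A(s-1)/(s-1)$. We have $A=1$ on $[1,3]$, and
$$A(s)=1+\int_2^{s-1}\frac{\log(t-1)}t\,dt\quad(3\le s\le5),\qquad B(s)=\log(s-1)\quad(2\le s\le4).$$

For $s\ge1$ define
$$H(s)=A(s)-\sup_{\mathcal R}\Phi^+(\mathcal R,s).$$
When $s\le3$, the supremum is restricted to regions on which $\sigma\le3/8$. The function $A-H$ is nondecreasing, and $H$ decays exponentially by Proposition 4. Unlike the function in [16], it may take negative values. Put
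$$H^-=\max(-H,0),\qquad h(s)=\int_{s-1}^\infty H(v)\frac{dv}v,\qquad\langle K\rangle=\int_1^\infty H(v)K(v)\frac{dv}v.$$

**Lemma 5.1.** (i) *Let $s\ge2$. Suppose that $(\mathbf t,t)$ is admissible for $\mathbf t\in\mathcal R$ and $0<t<\sigma/s$, which is automatic if $s\ge5/2$. Suppose also that either $s\ge4$, or $d\ge\underline d^{1/s}$ on $\mathcal R$. Then $\Phi^-(\mathcal R,s)\ge B(s)+h(s)$.*

(ii) *If $s\ge7/2$, or if $k=0$ and $s=25/8$, then*
$$\Phi^+(\mathcal R,s)\le A(s)-\Big\langle\log^+\frac{v+1}{s-1}\Big\rangle.$$

*Proof.* Buchstab's identity reads
$$\Phi(\mathcal R,s)=\Phi(\mathcal R,s_1)-\sum_{d\in\mathcal R}\ \sum_{\underline d^{1/s_1}\le p<\underline d^{1/s}}S(\mathcal A_{dp},p).\tag{5.2}$$
Write $p=N^t=(\underline{dp})^{1/v}$. Then $v=\sigma/t-1$ and $\frac{|dt|}{t(\sigma-t)}=\frac{dv}{\sigma v}$.

In (i), if $v\le3$ then $dp\ge p^2\ge(\underline{dp})^{2/3}$, so $\underline{dp}\le N^{3/8}$. Cut the range of $v$ into short intervals and use the definition of $H$. After normalisation, the double sum is at most $\int_{s-1}^{s_1-1}(A-H)\,dv/v$. Now let $s_1\to\infty$ and use Proposition 4.

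For (ii), apply (i) to the terms of (5.2). When $k=0$ and $s=25/8$, the hypothesis of (i) is supplied by (4.3). We get $A(s)-\int_{s-1}^\infty h(u)\,du/u$, which is the stated expression. ∎

For $v\ge3/2$ put
$$\lambda(v)=\log\frac{2(v+1)}5,\qquad\kappa(v)=\frac25\Big(v-\frac32\Big)-\lambda(v)\ge0.$$

**Lemma 5.2.** *We have*
$$\int_{7/2}^\infty H^-(v)\Big(\lambda(v)+\frac35\Big)\frac{dv}v\le\int_{3/2}^{7/2}H^-(v)\kappa(v)\frac{dv}v.$$

*Proof.* For $s\ge7/2$, Lemma 5.1(ii) gives $H^-(s)\le\int H^-(v)\log^+\frac{v+1}{s-1}\,\frac{dv}v$. Integration over $s$ yields
$$\int_{7/2}^\infty H^-(v)\,dv\le\frac52\int_{3/2}^\infty H^-(v)\kappa(v)\frac{dv}v.$$
Move the part $v\ge7/2$ to the left side. ∎

The next result is the form in which we use the switching principle.

**Proposition 5.** *If $\mathcal B$ is bilinear, then $N-b$ is prime for at most $6.6\,C_N|\mathcal B|/\log N$ elements $b\in\mathcal B$, once $N$ is large.*

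*Proof.* Put $g=A(7/2)-1+H^-(7/2)$. Since $A-H$ is nondecreasing, $H^-(v)\le g+1-A(v)$ for $v\le7/2$. Lemmas 5.1(ii) and 5.2 give
$$g\le A(7/2)-1+\int_{3/2}^{7/2}(g+1-A)(\lambda+\kappa)\frac{dv}v\le0.0467+0.2917g-0.0018.$$
Hence $g<0.064$. Extend $\kappa$ by zero below $3/2$. For $k=0$, the same lemmas give
$$\Phi^+\Big(\mathcal R,\frac{25}8\Big)\le A\Big(\frac{25}8\Big)+\int_{9/8}^{7/2}(g+1-A)\Big(\log\frac{8(v+1)}{17}+\kappa\Big)\frac{dv}v.$$
The right side is at most $1.0037+0.453g-0.0022<1.031$. Here $\Theta(\mathcal R)=6.4\,C_N|\mathcal B|/\log N$, and $6.4\cdot1.031<6.6$. ∎

## § 6. Functional inequalities for $H$

From now on $\mathcal B$ is the set of primes. Put $B^*(s)=B(s)$ for $s\ge5/2$, and
$$B^*(s)=\log\tfrac32-0.936\big(\tfrac52-s\big)\qquad(2\le s\le\tfrac52).$$

**Lemma 6.1.** *If $s\ge2$ and $d\ge\underline d^{1/s}$ on $\mathcal R$, then $\Phi^-(\mathcal R,s)\ge B^*(s)+h(\max(s,5/2))$.*

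*Proof.* By Lemma 5.1(i) we may assume $s<5/2$. Use (5.2) with $s_1=5/2$. The double sum counts primes $N-dpm$, where $m$ has no prime factor below $p$.

Since $d\ge p$ and $p\le\underline{dp}\le p^{3/2}$, we have $N^{5/14}\le dp\le N^{5/8}$ and $N/dp\ge p^2$. So the products $dpm$ form a bilinear set. By Lemma 2.3 and Proposition 5, the double sum is at most
$$\big(\tfrac14\cdot6.6\cdot0.5672+o(1)\big)\big(\tfrac52-s\big)\Theta(\mathcal R).$$
The numerical factor is less than $0.936$. ∎

For $s<s'$, let $\mu_{s,s'}$ be the measure $\dfrac{s'\,du}{2u(s'-u)}$ on $[s'-s'/s,\ s'-1]$. We define a function $\Psi$, and kernels $K_s(v)$ which vanish for $v<3/2$.

For $2.5\le s\le2.9$, put $s'=6.4-s$ and
$$\Psi(s)=1-A(s')+\int B^*\,d\mu_{s,s'}-0.468\Big((s+s')\log\frac{s'}s-2(s'-s)\Big),$$
$$K_s(v)=\log^+\frac{v+1}{s'-1}+\mu_{s,s'}([0,v+1])\qquad(v\ge\tfrac32).$$
For $3\le s\le3.5$, put
$$\Psi(s)=\int_{s-1}^{5/2}\big(B^*(u)-B(u)\big)\frac{du}u,\qquad K_s(v)=\log\frac{v+1}{s-1}\qquad(v\ge\tfrac32).$$

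**Proposition 6.** *For $s\in[2.5,2.9]\cup[3,3.5]$ we have $H(s)\ge\Psi(s)+\langle K_s\rangle$.*

*Proof.* For $s\ge3$, apply Lemma 6.1 to the terms of (5.2) and let $s_1\to\infty$.

For $s\le2.9$ we use Chen's first weighted inequality ([4]; [16], Lemma 4.1). With all primes in $[z,z')$, and up to a negligible contribution from repeated prime factors,
$$S(\mathcal A_d,z')\le S(\mathcal A_d,z)-\frac12\sum_pS(\mathcal A_{dp},z)+\frac12\sum_{p_1<p_2<p_3}S(\mathcal A_{dp_1p_2p_3},p_2).\tag{6.1}$$
Indeed, a cofactor with $j$ prime factors in $[z,z')$ and none below $z$ has weight $1-\frac j2+\frac12\max(j-2,0)\ge0$ on the right.

Take $z=\underline d^{1/s'}$ and $z'=\underline d^{1/s}$. Lemma 5.1(ii) applies to the first term, since $s'\ge3.5$. In the second term the moduli $dp$ are admissible, since $s\ge2.5$. By Lemma 6.1, the subtracted term is at least
$$\int\big(B^*(u)+h(\max(u,5/2))\big)\,d\mu_{s,s'}(u)$$
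after normalisation.

The last sum counts primes $N-dp_1p_2p_3m$. One of $d,\ dp_1,\ dp_1p_2,\ dp_1p_2p_3$ lies in $[N^{1/3},N^{2/3}]$, so Proposition 5 applies. Since $\sigma\le3/8$, we have $N/d\ge\underline d^2$, and so $N/(dp_1p_2p_3)\ge p_2^2$. By Lemma 2.3, the last term is at most
$$0.468\iiint_{1/s'\le t\le u\le v\le1/s}\frac{dt\,du\,dv}{tu^2v}=0.468\Big((s+s')\log\frac{s'}s-2(s'-s)\Big)$$
after normalisation. ∎

Extend $\Psi$ by the value $\Psi(2.5)$ on $[1,2.5)$, and by the value $\Psi(3)$ on $(2.9,3)$.

**Table 1.** Values of $\Psi$

| $s$ | 2.5 | 2.6 | 2.7 | 2.8 | 2.9 | 3 | 3.25 | 3.5 |
|---|---|---|---|---|---|---|---|---|
| $\Psi(s)$ | 0.01173 | 0.00817 | 0.00379 | −0.00095 | −0.00569 | −0.01029 | −0.00306 | 0 |

Numerical integration gives
$$\int_{2.5}^{3.5}\Psi\,\frac{dv}v>-0.00041,\qquad\int_{2.5}^{3.5}(\Psi\lambda-\Psi^-\kappa)\frac{dv}v>-0.00043,\qquad\int_{2.5}^{3.5}\Psi^-\kappa\,\frac{dv}v<0.0002.\tag{6.2}$$

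Call a kernel $K\ge0$ *standard* if $K=\lambda+\theta$ on $[2.5,\infty)$ for a constant $\theta\in[0,0.23]$. All the $K_s$ are standard. For a standard kernel, Lemma 5.2 gives
$$\langle K\rangle\ge\mathcal J_K(H):=\int_1^{3.5}HK\,\frac{dv}v-\int_{1.5}^{3.5}H^-\kappa\,\frac{dv}v.\tag{6.3}$$
The functional $\mathcal J_K$ is increasing. By (6.2),
$$\mathcal J_K(\Psi)\ge0.0117\,m(K)-0.00053,\qquad m(K)=\int_1^{2.5}K\,\frac{dv}v.\tag{6.4}$$

**Corollary 1.** *We have $H\ge\Psi$ on $[1,3.5]$, and $H\ge\Psi+0.0012$ on $[1,3]$. Moreover $H\ge-0.011$ everywhere, and $h(5)\ge-0.0002$.*

*Proof.* One computes that $m(K_s)>0.083$ for all our $s$, and $m(K_s)>0.15$ for $s\le3$.

Let $\tau\ge0$ be the least number with $H\ge\Psi-\tau$ on $[1,3.5]$. We have $K_s+\kappa\le\lambda+\frac35+\kappa=\frac25v$. So (6.3) and (6.4) give
$$\langle K_s\rangle\ge\mathcal J_{K_s}(\Psi)-0.8\tau\ge-0.8\tau.$$
Since $H$ is nonincreasing on $[1,3]$, Proposition 6 shows that $\tau\le0.8\tau$. Hence $\tau=0$.

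It follows that $\langle K_s\rangle\ge0.0117\cdot0.15-0.00053>0.0012$ for $s\le3$, which gives the second assertion. The last two follow from $\Psi\ge-0.011$, Lemmas 5.1(ii) and 5.2, and (6.2). ∎

## § 7. Proof of Theorem 1

Apply (6.1) with $d=1$, $z=N^{0.16}$ and $z'=N^{0.26}$. This corresponds to $s'=125/32$ and $s=125/52$. For $k=0$ we have $\Theta(\mathcal R)\sim6.4\,\Theta(N)$.

The primes $p<z'$ are admissible by (4.2). Since $2\cdot0.26+3\cdot0.16=1$, condition (4.3) allows us to use Lemma 5.1(i) for every $S(\mathcal A_p,z)$. We bound the triple sum by Lemma 2.3 and Proposition 5. The result is
$$\limsup_{N\to\infty}\frac{D(N)}{\Theta(N)}\le6.4\Big(A(s')-\int B\,d\mu_{s,s'}-\langle K\rangle\Big)+3.3\,\mathcal I,$$
where
$$K(v)=\log^+\frac{v+1}{s'-1}+\mu_{s,s'}([0,v+1])\qquad(v\ge1),$$
$$\mathcal I=\iiint_{0.16\le t\le u\le v\le0.26}\omega\Big(\frac{1-t-u-v}u\Big)\frac{dt\,du\,dv}{tu^2v}.$$

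Numerically,
$$A(s')<1.12598,\qquad\int B\,d\mu_{s,s'}>0.17008,\qquad\mathcal I<0.0558.$$
In $\mathcal I$, products of four primes contribute about $0.05060$, products of five primes about $0.00495$, and the rest less than $10^{-6}$.

The kernel $K$ is standard, with $\theta=0.213\ldots$. It satisfies $m(K)>0.188$ and $\int_1^3K\,dv/v>0.3$. By (6.3), (6.4) and Corollary 1,
$$\langle K\rangle\ge0.0117\cdot0.188-0.00053+0.0012\cdot0.3>0.002.$$
Therefore
$$\limsup_{N\to\infty}\frac{D(N)}{\Theta(N)}\le6.4\,(0.9559-0.002)+3.3\cdot0.0558=6.2891<6.29.\qquad∎$$

## § 8. Proofs of Theorems 2 and 3

Let $z=N^{1/8}$. Chen's weights [3] give
$$D_{1,2}(N)\ge S(\mathcal A,z)-\frac12\sum_{z\le p<N^{1/3}}S(\mathcal A_p,z)-\frac12\Omega+O(N^{7/8}),$$
where $\Omega$ counts the primes $N-p_1p_2p_3$ with $z\le p_1<N^{1/3}\le p_2\le p_3$.

By Lemma 5.1(i) and Corollary 1, the first term is at least $(6.4+o(1))\Theta(N)$ times
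$$B(5)+h(5)>1.401-0.0002.$$

The primes in the second term are admissible by (4.2). Their sifting parameter is $u=8\sigma$, so $\sigma\le3/8$ whenever $u\le3$. Since $H\ge-0.011$, the sum is at most $(6.4+o(1))\Theta(N)$ times
$$\int_{7/3}^4\big(A(u)+0.011\big)\frac{5\,du}{u(5-u)}<1.597.$$

By Proposition 5,
$$\Omega\le(6.6+o(1))\,\Theta(N)\int_{1/8}^{1/3}\frac{\log(2-3t)}{t(1-t)}\,dt,$$
and the integral is less than $0.3632$. Theorem 2 follows, because
$$6.4\,(1.4008-0.7985)-3.3\cdot0.3632>2.65.\qquad∎$$

Proposition 3 holds for every residue $0<|a|\le x$. So §§5–8 apply equally to $\{p+2:p\le x\}$, with residue $-2$ for the primes and residue $2$ for the bilinear sets. The quantity $\Theta(N)$ is replaced by $\frac12\Pi(x)$. This proves Theorem 3. ∎
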